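\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The normalized Cauchy transform]{Mixed weak estimates and divergence for the normalized Cauchy transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{30E20, 42B25, 42A20, 30J05}
\keywords{Mixed inequalities, Cauchy transform, Clark measures, divergent Fourier series}

\begin{abstract}
Let $\mu$ be a positive measure on the unit circle, let $K$ denote the Cauchy integral, and let $C_\mu f=K(f\mu)/K\mu$. Poltoratski proved in J. Amer. Math. Soc. \textbf{16} (2003), 1--17, that the nontangential maximal operator $f\mapsto (C_\mu f)^*$ is bounded on $L^p(\mu)$ for $1<p<2$ and has weak type $(2,2)$. We decide both endpoints. The mixed inequality
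\[\mu\left(\left\{\xi: (C_\mu f)^*(\xi)>t\right\}\right)\leq \frac{C}{t}\int |f|\,d\mu\]
holds with no assumption on $\mu$. The strong type $(2,2)$ fails: there are a singular $\mu$ and a continuous $f$ with $(C_\mu f)^*\notin L^2(\mu)$.

For the same pair, the Taylor series of $C_\mu f$ diverges $\mu$-almost everywhere, although it is known to converge in $L^2(\mu)$. Thus Carleson's theorem does not extend to Clark measures. We also show that Ces\`aro means of any positive order restore almost everywhere convergence.
\end{abstract}

\maketitle

\section*{Introduction}

A mixed weak estimate controls the level sets of an operator that has been divided by a weight. The first one is due to E. Sawyer \cite{Sawyer}, who showed that
\begin{equation}\label{sawyer}
uv\left(\left\{x: \frac{|T(fv)(x)|}{v(x)}>t\right\}\right)\leq \frac{C}{t}\int |f|uv\,dx
\end{equation}
when $u,v\in A_1$ and $T$ is the Hardy--Littlewood maximal operator $M$ on the line. Cruz-Uribe, Martell and P\'erez \cite{CMP} obtained \eqref{sawyer} in $\R^n$, also for Calder\'on--Zygmund operators, and Li, Ombrosi and P\'erez \cite{LiOP} reached $v\in A_\infty$. Berra \cite{Berra} carried Sawyer's argument over to maximal operators of $L^r\log^\delta L$ type.

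Some hypothesis on $v$ is needed. For $T=M$, $u=1$, $v=(1+|x|)^{-1}$ and $fv=\chi_{[0,1]}$, the left side of \eqref{sawyer} is infinite when $t<1$. Complex analysis offers a version of $T(fv)/v$ which makes sense for every measure. For a finite measure $\nu$ on the unit circle $\T$ and $z$ in the unit disc $\D$, put
\[K\nu(z)=\int_\T\frac{d\nu(\eta)}{1-\bar\eta z}.\]
If $\mu\neq0$ is positive then $K\mu$ has no zeros, and the \emph{normalized Cauchy transform} of $f\in L^1(\mu)$ is
\[C_\mu f=\frac{K(f\mu)}{K\mu}.\]
This operator is central in the theory of rank one perturbations and model spaces; see \cite{CMR}. If $\mu$ is a singular probability measure, then $\theta=1-1/K\mu$ is inner, $\mu$ is one of its Clark measures, and $C_\mu$ maps $L^2(\mu)$ unitarily onto $H^2\ominus\theta H^2$ \cite{Clark}.

Aleksandrov \cite{Al89} studied the size of $C_\mu f$ with respect to Lebesgue measure. He proved that $C_\mu$ maps $L^p(\mu)$ into $H^p$ for $1<p\leq2$, with a weak type substitute at $p=1$. The behavior with respect to $\mu$ itself was found by Poltoratski. In \cite{P93} he showed that $C_\mu f$ tends nontangentially to $f$ almost everywhere for the singular part of $\mu$; another proof is in \cite{JL}. In \cite{P03} he considered the maximal operator $f\mapsto(C_\mu f)^*$, where
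\[F^*(\xi)=\sup_{z\in\Gamma(\xi)}|F(z)|,\qquad \Gamma(\xi)=\{z\in\D:|z-\xi|<\gamma(1-|z|)\},\]
and $\gamma>1$ is fixed. He proved that it is bounded on $L^p(\mu)$ for $1<p<2$, has weak type $(2,2)$, and can be unbounded for $p>2$.

Two cases are left undecided by that theorem: the weak type $(1,1)$ and the strong type $(2,2)$. We know of no later work that settles either. The first is a mixed estimate for an arbitrary measure, and it is true.

\begin{teo}\label{teo_weak}
Let $\mu\neq0$ be a finite positive measure on $\T$. For every finite complex measure $\nu$ on $\T$ and every $t>0$,
\[\mu\left(\left\{\xi\in\T:\left(\frac{K\nu}{K\mu}\right)^*(\xi)>t\right\}\right)\leq 128(\gamma+2)^4\,\frac{\norm{\nu}}{t}.\]
In particular, $f\mapsto(C_\mu f)^*$ maps $L^1(\mu)$ into $L^{1,\infty}(\mu)$.
\end{teo}

The same proof gives an inequality for the conjugate function. For all $f\in L^1(\T)$ and all nonnegative $v\in L^1(\T)$,
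\begin{equation}\label{conjugada}
v\left(\left\{|\tilde f|>t\,(v+|\tilde v|)\right\}\right)\leq \frac Ct\norm{f}_{L^1(\T)},
\end{equation}
with an absolute constant. This has the form of the dual problem of Muckenhoupt and Wheeden \cite{LOP,RR}, with $v+|\tilde v|$ in place of $Mv$.

Before turning to $p=2$ we recall a related question. Write $S_nF$ for the $n$-th Taylor polynomial of $F$. If $\mu$ is singular and $f\in L^2(\mu)$, then $S_nC_\mu f\to f$ in $L^2(\mu)$ \cite{P93}. This gives a Fourier expansion for every singular measure, which is also the one produced by the Kaczmarz algorithm \cite{KM,HW}. It is Abel summable $\mu$-almost everywhere, and the analogue of Luzin's problem asks whether it converges $\mu$-almost everywhere. To our knowledge this too has been open.

Both questions about $L^2$ have a positive answer on average. Lebesgue measure is the mean of the Clark measures of $\theta$ \cite{Al87}. So, for a fixed $F\in H^2\ominus\theta H^2$, the theorems of Hardy--Littlewood and Carleson \cite{Carleson} give square integrability of $F^*$ and almost everywhere convergence for almost every Clark measure. For an individual measure both conclusions can fail. We denote
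\[F^+(\xi)=\sup_{0\leq r<1}|F(r\xi)|\leq F^*(\xi),\qquad S^*F(\xi)=\sup_{n}|S_nF(\xi)|.\]

\begin{teo}\label{teo_div}
There exist a singular probability measure $\mu$ on $\T$ and a continuous function $f$ such that
\begin{enumerate}
\item[(a)] $(C_\mu f)^+\notin L^{2,q}(\mu)$ for every $q<\infty$; in particular $(C_\mu f)^*\notin L^2(\mu)$;
\item[(b)] $S^*C_\mu f=\infty$ $\mu$-almost everywhere.
\end{enumerate}
These properties hold for a residual set of pairs $(\mu,f)$, when probability measures carry the weak$^*$ topology and continuous functions carry the uniform norm.
\end{teo}

The two endpoint results determine the order of the constants in Poltoratski's theorem.

\begin{coro}\label{coro_normas}
For $1<p<2$, the supremum over $\mu$ of the norm of $f\mapsto(C_\mu f)^*$ on $L^p(\mu)$ is comparable to $(p-1)^{-1}(2-p)^{-1/2}$, with constants depending only on $\gamma$.
\end{coro}

The divergence in Theorem~\ref{teo_div} disappears under any Ces\`aro method.

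\begin{teo}\label{teo_cesaro}
Let $\mu\neq 0$ be a finite positive singular measure, $f\in L^2(\mu)$ and $\alpha>0$. Then the Taylor series of $C_\mu f$ is $(C,\alpha)$ summable to $f(\xi)$ for $\mu$-almost every $\xi$.
\end{teo}

The idea behind Theorem~\ref{teo_weak} resembles one in \cite{Berra}. There the weight is truncated at the height of the level set, by means of $v_k=\min\{v^r,b_{k+1}\}$. The truncated weight is small enough to be summed, while its averages over the cubes of the level set remain comparable to that height \cite[Lemma 7]{Berra}. We truncate the denominator $G=K\mu$ at the height $\Phi$ of the numerator. Since a minimum is not holomorphic, we use instead the parallel sum $G\Phi/(G+\Phi)$, familiar from network theory \cite{AD}. Its real part is the Poisson integral of a measure of small mass, whose Poisson averages dominate those of $\mu$ on the level set.

For Theorem~\ref{teo_div} we split each atom of a discrete measure into a tight cluster. Near a cluster, $C_\mu f$ looks like the Cauchy integral of a measure that we are free to choose. Part (b) then follows from Kolmogorov's example \cite{Kolmogorov}, in the form based on point masses and Kronecker's theorem (see \cite{Stein}). The use of Baire's theorem is in the spirit of \cite{Simon}.

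Our proof of Theorem~\ref{teo_weak} depends on taking reciprocals of holomorphic functions. We do not address the analogous question for the Riesz transforms in higher dimensions.

In \S1 we fix the notation and recall the classical facts we need. The truncation and the discrete examples are in \S2, and the theorems are proved in \S3.

\section{Preliminaries and basic facts}

All measures are finite Borel measures, and $\norm{\nu}$ is the total variation of $\nu$. For $z\in\D$ and $\eta\in\T$ we write
\[k_z(\eta)=\frac1{1-\bar\eta z},\qquad P_z(\eta)=\frac{1-|z|^2}{|\eta-z|^2},\qquad P\nu(z)=\int_\T P_z\,d\nu.\]
Since $2\re k_z=P_z+1$, a positive measure $\mu$ satisfies
\begin{equation}\label{parte_real}
2\re K\mu=P\mu+\norm{\mu}.
\end{equation}
By the theorem of Herglotz, a nonnegative harmonic function $U$ in $\D$ equals $P\sigma$ for a positive measure $\sigma$ with $\norm{\sigma}=U(0)$.

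The following maximal theorem is classical. We give the proof in order to keep track of the constant.

\begin{lema}\label{lema_maximal}
If $\mu$ and $\sigma$ are positive measures and $t>0$, then
\[\mu\left(\{\xi\in\T: P\sigma(z)>tP\mu(z)\text{ for some }z\in\Gamma(\xi)\}\right)\leq 2(\gamma+2)^4\,\frac{\norm{\sigma}}{t}.\]
\end{lema}

\begin{proof}
Let $z\in\Gamma(\xi)$ and $r=|z|$. Then $|z-r\xi|\leq(\gamma+1)(1-r)$, and both $z$ and $r\xi$ are at distance $1-r$ from $\T$. Hence $P_z/P_{r\xi}$ lies between $(\gamma+2)^{-2}$ and $(\gamma+2)^2$. So $P\sigma(z)>tP\mu(z)$ implies $P\sigma(r\xi)>t'P\mu(r\xi)$, where $t'=t(\gamma+2)^{-4}$.

Each nonempty set $\{P_{r\xi}>s\}$ is an open arc centered at $\xi$, possibly all of $\T$. Integrating in $s$, we see that one of these arcs $I$ satisfies $\sigma(I)>t'\mu(I)$. Let $\Omega$ be the union of all open arcs with this property. A compact subset of $\Omega$ is covered by finitely many of them, and in a minimal cover no point belongs to three arcs. Therefore $\mu(\Omega)\leq2\norm{\sigma}/t'$.
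\end{proof}

If $\mu$ is positive and singular, then $P\mu(r\xi)\to\infty$ for $\mu$-almost every $\xi$. Together with the relative Fatou theorem (see \cite{CMR}), this shows that for real $h\in L^1(\mu)$
\begin{equation}\label{fatou}
\lim_{r\to1}\frac{\re K(h\mu)(r\xi)}{\re K\mu(r\xi)}=h(\xi)\qquad\text{for $\mu$-almost every }\xi.
\end{equation}
The corresponding statement without real parts is much deeper. We use it only for Theorem~\ref{teo_cesaro}.

\begin{teo}[Poltoratski \cite{P93}]\label{teo_polt}
If $\mu\neq0$ is positive and singular and $f\in L^1(\mu)$, then $C_\mu f(r\xi)\to f(\xi)$ as $r\to1$ for $\mu$-almost every $\xi$.
\end{teo}

For $\alpha>0$ let $A_n^\alpha=\binom{n+\alpha}{n}$, which is comparable to $n^\alpha$ for $n\geq1$. The $(C,\alpha)$ means $S_n^\alpha F(\xi)$ of the Taylor series of $F$ are defined by
\begin{equation}\label{def_cesaro}
\sum_{n\geq0}A_n^\alpha\, S_n^\alpha F(\xi)\,z^n=\frac{F(\xi z)}{(1-z)^{1+\alpha}}.
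\end{equation}

Finally, we recall Kronecker's theorem. If the real numbers $\beta_1,\dots,\beta_d$ are linearly independent over $\Q$, then $\{(e^{is\beta_1},\dots,e^{is\beta_d}):s>0\}$ is dense in $\T^d$.

\section{Auxiliary lemmas}

We begin with the holomorphic truncation.

\begin{lema}\label{lema_trunc}
Let $G$ and $\Phi$ be holomorphic in $\D$ with positive real parts, and let $\Phi(0)$ be real. Then there is a positive measure $\sigma$ such that $\norm{\sigma}\leq\Phi(0)$ and
\[P\sigma(z)\geq\tfrac14\re G(z)\qquad\text{whenever }|\Phi(z)|\geq|G(z)|.\]
\end{lema}

\begin{proof}
Define $\Psi$ by $1/\Psi=1/G+1/\Phi$. Taking reciprocals preserves the right half-plane, so $\Psi$ is holomorphic with positive real part. Write $\re\Psi=P\sigma$. Then
\[\norm{\sigma}\leq|\Psi(0)|\leq\frac1{\re(1/\Psi(0))}\leq\Phi(0).\]
At a point where $|\Phi|\geq|G|$ we have $|\Psi|\geq|G|/2$, and so
\[\re\Psi=|\Psi|^2\re\frac1\Psi\geq|\Psi|^2\,\frac{\re G}{|G|^2}\geq\frac14\re G.\qedhere\]
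\end{proof}

The next lemma is used for Corollary~\ref{coro_normas} and Theorem~\ref{teo_cesaro}. Its last assertion is the weak type estimate of \cite{P03}, which we need with a constant independent of $\mu$.

\begin{lema}\label{lema_U}
Let $\mu\neq0$ be positive and let $f\in L^2(\mu)$ be real. Put $G=K\mu$, $F=C_\mu f$ and
\[U(z)=\int_\T|f-F(z)|^2\re k_z\,d\mu.\]
Then $U$ is harmonic in $\D$, and
\begin{equation}\label{derivada}
(1-|z|)|F'(z)|\leq2\left(U(z)\re\frac1{G(z)}\right)^{1/2}.
\end{equation}
Moreover, $\mu(\{F^*>t\})\leq16(\gamma+2)^4\,t^{-2}\norm{f}_{L^2(\mu)}^2$ for every $t>0$.
\end{lema}

\begin{proof}
Expanding the square,
\begin{equation}\label{expansion}
U=\re K(f^2\mu)-2\re F\,\re K(f\mu)+|F|^2\re G.
\end{equation}
Now $K(f\mu)=FG$ and $2\re F\,\re(FG)=\re(F^2G)+|F|^2\re G$. Hence $U=\re\big(K(f^2\mu)-F^2G\big)$ is harmonic.

Differentiating $FG=K(f\mu)$ gives $F'(z)G(z)=\int(f-F(z))\,\partial_zk_z\,d\mu$. Also
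\[|\partial_zk_z|=\frac{P_z}{1-|z|^2}\leq\frac{2\re k_z}{1-|z|}.\]
By the Cauchy--Schwarz inequality, $(1-|z|)|F'||G|\leq2(U\re G)^{1/2}$, which is \eqref{derivada}.

Since $F(0)$ is the $\mu$-mean of $f$, we have $U(0)\leq\norm{f}_{L^2(\mu)}^2$. Thus $2U+2\re K(f^2\mu)=P\sigma$ with $\norm{\sigma}\leq4\norm{f}_{L^2(\mu)}^2$. Integrating the inequality $|F(z)|^2\leq2|f-F(z)|^2+2f^2$ against $\re k_z\,d\mu$ we get $|F|^2\re G\leq P\sigma$. By \eqref{parte_real}, $|F(z)|>t$ implies $P\sigma(z)>\frac{t^2}2P\mu(z)$, and Lemma~\ref{lema_maximal} applies.
\end{proof}

The rest of this section prepares the proof of Theorem~\ref{teo_div}. By a \emph{model} we mean a probability measure $\omega$ with $d\geq2$ atoms and no other mass, supported in $(-2,2)$. We associate with it the rational functions
\[G_\omega(z)=\int\frac{d\omega(x)}{x-z},\qquad F_\omega(z)=\frac1{G_\omega(z)}\int\frac{x\,d\omega(x)}{x-z}=z+\frac1{G_\omega(z)}.\]
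So $F_\omega$ is the normalized Cauchy transform of the function $x$ in the half-plane. Between two consecutive atoms $G_\omega$ increases from $-\infty$ to $\infty$. Its $d-1$ zeros $a_j$ are therefore real and simple, and they interlace with the atoms. Since $F_\omega$ is bounded at infinity,
\begin{equation}\label{fracciones}
F_\omega(z)=b-\sum_{j}\frac{r_j}{a_j-z},\qquad b\in\R,\quad r_j=\frac1{G_\omega'(a_j)}>0.
\end{equation}
We call the $a_j$ the \emph{poles} of the model.

\begin{lema}\label{lema_cantor}
There is an absolute constant $c_0>0$ such that for every integer $J\geq1$ some model $\omega$ satisfies
\[\omega\Big(\Big\{x:\sup_{y>0}|F_\omega(x+iy)|>t\Big\}\Big)\geq\frac{c_0}{t^2}\qquad\text{for }\ \frac13\leq t\leq\frac{10^J}3.\]
\end{lema}

\begin{proof}
Let $\nu$ give mass $2^{-J}$ to each point $\sum_{k=1}^Js_k20^{-k}$, where $s_k=\pm1$, and put
\[\psi(z)=z+\int\frac{d\nu(a)}{a-z}.\]
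On each of the $2^J+1$ intervals complementary to the support of $\nu$, the function $\psi$ increases from $-\infty$ to $\infty$. This accounts for all its zeros, and they lie in $(-2,2)$. Since $-1/\psi(z)\sim-1/z$ at infinity, we have $-1/\psi=G_\omega$, where $\omega$ is the model giving mass $1/\psi'(x)$ to each zero $x$ of $\psi$. Consequently
\[F_\omega(z)=-\int\frac{d\nu(a)}{a-z}.\]

Fix $0\leq j<J$ and signs $s_1,\dots,s_j$. Set
\[c=\sum_{k=1}^js_k20^{-k},\quad \ell=20^{-j-1},\quad \lambda=\frac{2^{-j-1}}{\ell}=10^{j+1},\quad I=\Big[c-\frac\ell2,c+\frac\ell2\Big].\]
Call an atom of $\nu$ \emph{near} if its first $j$ signs are the given ones, and \emph{far} otherwise. The near atoms place mass $2^{-j-1}$ within distance $\ell/19$ of each of the points $c\pm\ell$. The far atoms whose signs first differ at the index $k\leq j$ have total mass $2^{-k}$, and their distance to $I$ is at least $(\frac{36}{19}-\frac1{40})20^{-k}\geq20^{-k}$. Thus, for $x\in I$,
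\[|x|+\int_{\rm far}\frac{d\nu(a)}{|a-x|}\leq\sum_{k=0}^j10^k\leq\frac\lambda9.\]
At $x=c+\ell/2$ the near atoms contribute to $\psi$ at least $\lambda(\frac{38}{21}-\frac{38}{55})>\lambda$. At $x=c-\ell/2$ they contribute less than $-\lambda$. So $\psi$ has a zero $x_c\in I$.

The distance from $x_c$ to any near atom is between $\ell/3$ and $2\ell$. Therefore
\[\psi'(x_c)=1+\int\frac{d\nu(a)}{(a-x_c)^2}\leq\sum_{k=0}^j200^k+\frac{9\cdot2^{-j}}{\ell^2}\leq20\cdot200^{j+1}\]
and
\[|F_\omega(x_c+i\ell)|\geq\int\frac{\ell\,d\nu(a)}{(a-x_c)^2+\ell^2}\geq\frac{2^{-j}}{5\ell}>\frac\lambda3.\]
The $2^j$ intervals $I$ are disjoint, so the points $x_c$ have total $\omega$-measure at least $2^j/(20\cdot200^{j+1})=\lambda^{-2}/40$. This proves the desired estimate for $\lambda/30\leq t\leq\lambda/3$, with $c_0=1/36000$. These ranges cover $[1/3,10^J/3]$ as $j$ varies.
\end{proof}

\begin{lema}\label{lema_cheb}
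Given $L>0$ and $0<\eta<1$, there is a model $\omega$ whose atoms and poles, taken together, are linearly independent over $\Q$, and such that
\[\omega\Big(\Big\{x:\sum_j\frac{r_j}{|x-a_j|}>L\Big\}\Big)>1-\eta.\]
\end{lema}

\begin{proof}
We first ignore the independence. Let $\omega$ give mass $1/d$ to each zero $x_k=\cos\frac{(2k-1)\pi}{2d}$ of the Chebyshev polynomial $T_d$. Then $G_\omega=-T_d'/(d\,T_d)$, so $a_j=\cos\frac{j\pi}d$ for $1\leq j<d$. The equation $(1-x^2)T_d''-xT_d'+d^2T_d=0$ gives
\[r_j=-\frac{d\,T_d(a_j)}{T_d''(a_j)}=\frac1d\sin^2\frac{j\pi}d.\]
Put $\beta=\eta/4$ and suppose that $\beta d\leq k\leq(1-\beta)d$. For $k\leq j\leq k+\beta d/2$ we have $\sin\frac{j\pi}d\geq\beta$ and $|x_k-a_j|\leq\frac\pi d(j-k+\frac12)$. Hence
\[\sum_j\frac{r_j}{|x_k-a_j|}\geq\frac{\beta^2}\pi\log\frac{\beta d}2.\]
These atoms $x_k$ have total mass at least $1-2\beta-1/d$. So the required inequality holds for large $d$.

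Now move the $2d-1$ points $x_k$, $a_j$ slightly, so that they become linearly independent over $\Q$ and still interlace. Because of the interlacing, the function
\[-\prod_j(z-a_j)\Big/\prod_k(z-x_k)\]
equals $\sum_kp_k/(x_k-z)$ with $p_k>0$ and $\sum_kp_k=1$. It is therefore the function $G_\omega$ of a new model. The masses $p_k$ and the numbers $r_j$ depend continuously on the points, so the strict inequalities survive a small enough perturbation.
\end{proof}

We now transfer models to the circle. Let $\mu=\sum_lw_l\delta_{\xi_l}$ be a finitely supported probability measure on $\T$, with distinct $\xi_l$ and $w_l>0$, and let $\omega$ be a model. For small $\e>0$ the arcs $I_l=\{\xi_le^{i\e x}:|x|\leq3\}$ are pairwise disjoint. Define
\begin{equation}\label{racimos}
\mu_\e=\sum_l\sum_{x}w_l\,\omega(\{x\})\,\delta_{\xi_le^{i\e x}},
\end{equation}
where $x$ runs over the atoms of $\omega$. Then $\mu_\e\to\mu$ weak$^*$ as $\e\to0$. Choose continuous functions $g_{l,\e}$ supported in $I_l$, with $|g_{l,\e}|\leq2$ and $g_{l,\e}(\xi_le^{i\e x})=x$ for $|x|\leq2$.

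\begin{lema}\label{lema_transfer}
Fix $l$ and an atom $x$ of $\omega$. Put $F_\e=C_{\mu_\e}g_{l,\e}$ and $\zeta_\e=\xi_le^{i\e x}$. Then
\begin{equation}\label{transfer1}
\liminf_{\e\to0}F_\e^+(\zeta_\e)\geq\sup_{y>0}|F_\omega(x+iy)|.
\end{equation}
If the numbers $x-a_j$ are linearly independent over $\Q$, then also
\begin{equation}\label{transfer2}
\liminf_{\e\to0}S^*F_\e(\zeta_\e)\geq\sum_j\frac{r_j}{|x-a_j|}.
\end{equation}
\end{lema}

\begin{proof}
Let $z$ be in the upper half-plane. For each atom $x'$ of $\omega$,
\[\frac{i\e}{1-e^{i\e(z-x')}}\to\frac1{x'-z}\qquad\text{as }\e\to0.\]
The part of $\mu_\e$ outside $I_l$ makes a bounded contribution to $K\mu_\e(\xi_le^{i\e z})$, and $g_{l,\e}$ vanishes there. So
\[i\e\,K\mu_\e(\xi_le^{i\e z})\to w_lG_\omega(z),\qquad i\e\,K(g_{l,\e}\mu_\e)(\xi_le^{i\e z})\to w_lF_\omega(z)G_\omega(z).\]
Since $G_\omega(z)\neq0$, taking $z=x+iy$ gives
\begin{equation}\label{limite}
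F_\e(e^{-\e y}\zeta_\e)\to F_\omega(x+iy)\qquad\text{for every }y>0,
\end{equation}
and \eqref{transfer1} follows.

To prove \eqref{transfer2}, suppose that $S^*F_\e(\zeta_\e)\leq B<\infty$ along a sequence $\e\to0$. For $s>0$ put $\varphi_\e(s)=S_{\lfloor s/\e\rfloor}F_\e(\zeta_\e)$. The identity $F(\rho\zeta)=(1-\rho)\sum_nS_nF(\zeta)\rho^n$, with $\rho=e^{-\e y}$, reads
\[F_\e(e^{-\e y}\zeta_\e)=y\int_0^\infty\varphi_\e(s)e^{-ys}\,ds.\]
A subsequence of $\varphi_\e$ converges weak$^*$ in $L^\infty(0,\infty)$ to some $\varphi$ with $|\varphi|\leq B$. By \eqref{limite},
\[y\int_0^\infty\varphi(s)e^{-ys}\,ds=F_\omega(x+iy)\qquad\text{for every }y>0.\]
By \eqref{fracciones} and a direct integration, the same identity holds for
\[\varphi_0(s)=b-\sum_jr_j\,\frac{1-e^{is(x-a_j)}}{a_j-x}.\]
The Laplace transform is injective, so $\varphi=\varphi_0$ almost everywhere. Since $\varphi_0$ is continuous, $|\varphi_0|\leq B$ on $(0,\infty)$. Kronecker's theorem now yields $\sum_jr_j/|x-a_j|\leq\sup_{s>0}|\varphi_0(s)|\leq B$.
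\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{teo_weak}]
Write $\nu=\nu_1-\nu_2+i\nu_3-i\nu_4$ with $\nu_j$ positive and $\sum_j\norm{\nu_j}\leq2\norm{\nu}$. For each nonzero $\nu_j$, apply Lemma~\ref{lema_trunc} to $G=K\mu$ and $\Phi_j=4t^{-1}K\nu_j$. We obtain a positive measure $\sigma_j$ with $\norm{\sigma_j}\leq4\norm{\nu_j}/t$.

If $|K\nu(z)|>t|K\mu(z)|$, then $|\Phi_j(z)|>|G(z)|$ for some $j$. For this $j$, by \eqref{parte_real},
\[P\sigma_j(z)\geq\tfrac14\re K\mu(z)>\tfrac18P\mu(z).\]
Therefore Lemma~\ref{lema_maximal} gives
\[\mu(\{(K\nu/K\mu)^*>t\})\leq16(\gamma+2)^4\sum_j\norm{\sigma_j}\leq128(\gamma+2)^4\,\frac{\norm{\nu}}t.\qedhere\]
\end{proof}

The argument used only that $2\re K\mu>P\mu$, that $\re K\nu_j>0$, and that $K\nu_j(0)=\norm{\nu_j}$. It therefore applies with the kernel $(\eta+z)/(\eta-z)$ in place of $k_z$. Take $\mu=v\,dm$ and $\nu=f\,dm$, where $m$ is normalized Lebesgue measure, $v\not\equiv0$, and $f$ is real. The boundary values of the quotient are then $(f+i\tilde f)/(v+i\tilde v)$, which proves \eqref{conjugada}. A complex $f$ is split into its real and imaginary parts.

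\medskip

In the next proof we state two density properties as claims and verify them afterwards.

\begin{proof}[Proof of Theorem~\ref{teo_div}]
Let $X$ be the space of pairs $(\mu,f)$ with the topology in the statement. It is completely metrizable, and the pairs with finitely supported $\mu$ are dense in it.

The function $(\mu,f,z)\mapsto C_\mu f(z)$ is continuous on $X\times\D$, because $\re K\mu\geq1/2$. By Cauchy's formula, the Taylor coefficients of $C_\mu f$ are continuous on $X$. Let $W(\mu,f,\xi)$ stand for either $(C_\mu f)^+(\xi)$ or $S^*C_\mu f(\xi)$. As a supremum of continuous functions, $W$ is lower semicontinuous on $X\times\T$.

It follows that, for fixed $t$, the function
\[(\mu,f)\mapsto\mu(\{\xi:W(\mu,f,\xi)>t\})\]
is lower semicontinuous on $X$. Indeed, suppose that its value at $(\mu,f)$ exceeds $a$. Choose a compact set $E\subseteq\{W(\mu,f,\cdot)>t\}$ with $\mu(E)>a$. By compactness there are an open set $V\supseteq E$ and a neighborhood $\mathcal O$ of $(\mu,f)$ with $W>t$ on $\mathcal O\times V$. Finally, $\mu'(V)>a$ for all $\mu'$ close to $\mu$.

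By Fatou's lemma,
\[\Lambda_q(\mu,f)=\int_0^\infty\Big(t^2\mu(\{(C_\mu f)^+>t\})\Big)^{q/2}\,\frac{dt}t\]
is lower semicontinuous as well. Hence, for positive integers $q$ and $k$, the following sets are open:
\begin{align*}
\mathcal A_{q,k}&=\{(\mu,f):\Lambda_q(\mu,f)>k\},\\
\mathcal B_k&=\{(\mu,f):\mu(\{S^*C_\mu f>k\})>1-1/k\},\\
\mathcal C_k&=\{(\mu,f):\mu(V)>1-2^{-k}\text{ for some open $V$ with }m(V)<2^{-k}\}.
\end{align*}
Each $\mathcal C_k$ is dense, since it contains every pair with finitely supported $\mu$.

\begin{claim}\label{claim1}
Each set $\mathcal A_{q,k}$ is dense in $X$.
\end{claim}

\begin{claim}\label{claim2}
Each set $\mathcal B_k$ is dense in $X$.
\end{claim}

Granting the claims, Baire's theorem shows that the intersection of all these sets is a dense $G_\delta$. Let $(\mu,f)$ belong to it. The sets $\mathcal C_k$ and the Borel--Cantelli lemma show that $\mu$ is singular. The sets $\mathcal B_k$ give (b). The sets $\mathcal A_{q,k}$ give (a) for integer $q$, and hence for all finite $q$, because the spaces $L^{2,q}(\mu)$ increase with $q$.
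\end{proof}

\begin{proof}[Proof of Claim~\ref{claim1}]
Fix a pair $(\mu,f)$ with $\mu=\sum_lw_l\delta_{\xi_l}$ finitely supported, and fix $\delta>0$. It suffices to find, for all small $\e$, a function $f'$ with $\norm{f'-f}_\infty\leq2\delta$ and $(\mu_\e,f')\in\mathcal A_{q,k}$. Here $\mu_\e$ is defined by \eqref{racimos} from a model that does not depend on $\e$.

Take the model of Lemma~\ref{lema_cantor}, with $J$ to be chosen, and put $g=g_{1,\e}$. The model has finitely many atoms, so \eqref{transfer1} shows that for all small $\e$
\begin{equation}\label{cota_inferior}
\mu_\e(\{(C_{\mu_\e}g)^+>t/2\})\geq\frac{w_1c_0}{t^2}\qquad\text{for }\ \frac13\leq t\leq\frac{10^J}3.
\end{equation}
Let $f_\pm=f\pm\delta g$. Since $2\delta g=f_+-f_-$,
\[\{(C_{\mu_\e}g)^+>t/2\}\subseteq\{(C_{\mu_\e}f_+)^+>\delta t/2\}\cup\{(C_{\mu_\e}f_-)^+>\delta t/2\}.\]
For each $t$ in the range of \eqref{cota_inferior}, one of the two sets on the right has measure at least $w_1c_0/(2t^2)$. Integrating,
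\[\Lambda_q(\mu_\e,f_+)+\Lambda_q(\mu_\e,f_-)\geq\Big(\frac{\delta^2w_1c_0}8\Big)^{q/2}J\log10.\]
We choose $J$ so that the right side exceeds $2k$. Then one of the functions $f_\pm$ serves as $f'$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim2}]
Fix $(\mu,f)$ and $\delta$ as in the previous proof. Take the model of Lemma~\ref{lema_cheb} with $L=4k^2/\delta$ and $\eta=1/(2k)$. Call an atom $x$ \emph{good} if $\sum_jr_j/|x-a_j|>L$. For each atom $x$, the numbers $x-a_j$ are linearly independent over $\Q$. So by \eqref{transfer2}, for all small $\e$, every $l$ and every good $x$ there is $n=n(l,x,\e)$ with
\begin{equation}\label{suma_grande}
|S_nC_{\mu_\e}g_{l,\e}(\xi_le^{i\e x})|>L.
\end{equation}

Let the $\tau_l$ be independent random variables, uniformly distributed in $[0,\delta]$, and put $f_\tau=f+\sum_l\tau_lg_{l,\e}$. The functions $g_{l,\e}$ have disjoint supports, so $\norm{f_\tau-f}_\infty\leq2\delta$.

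Fix $l$, a good $x$, and all the variables except $\tau_l$. Then $S_nC_{\mu_\e}f_\tau(\xi_le^{i\e x})$ is an affine function of $\tau_l$, whose slope has modulus greater than $L$ by \eqref{suma_grande}. The values of $\tau_l$ for which it has modulus at most $k$ lie in an interval of length $2k/L$. Thus
\[S^*C_{\mu_\e}f_\tau(\xi_le^{i\e x})\leq k\]
with probability at most $2k/(L\delta)=1/(2k)$.

The points $\xi_le^{i\e x}$ with $x$ not good have total $\mu_\e$-measure less than $1/(2k)$. So the expected value of $\mu_\e(\{S^*C_{\mu_\e}f_\tau\leq k\})$ is less than $1/k$, and $(\mu_\e,f_\tau)\in\mathcal B_k$ for some $\tau$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro_normas}]
Denote the supremum by $N_p$. The weak type constants in Theorem~\ref{teo_weak} and Lemma~\ref{lema_U} do not depend on $\mu$, and the latter extends to complex $f$ by taking real and imaginary parts. The Marcinkiewicz interpolation theorem gives
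\[N_p^p\leq \frac{C_\gamma}{(p-1)(2-p)}.\]
This is the upper bound, because $(p-1)^{-1/p}\leq(p-1)^{-1}$ and $(2-p)^{-1/p}\leq2(2-p)^{-1/2}$.

For $\mu=m$ the operator $C_\mu$ is the Riesz projection, so $N_p\geq c/(p-1)$. Next, apply \eqref{cota_inferior} with $\mu=\delta_1$. Since $|g|\leq2$,
\[2^pN_p^p\geq c\int_1^{10^J/3}t^{p-3}\,dt\]
for every $J$, with $c>0$ absolute. Letting $J\to\infty$ we get $N_p\geq c'(2-p)^{-1/2}$. The first lower bound suffices for $p\leq3/2$ and the second for $p\geq3/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo_cesaro}]
We may assume that $f$ is real, and we use the notation of Lemma~\ref{lema_U}. For $\xi\in\T$ and $0\leq\rho<1$ put
\[E(\rho)=\left(\frac{U(\rho\xi)}{\re G(\rho\xi)}\right)^{1/2}.\]
By Theorem~\ref{teo_polt}, \eqref{fatou} and \eqref{expansion}, for $\mu$-almost every $\xi$ we have $F(\rho\xi)\to f(\xi)$ and $E(\rho)\to0$ as $\rho\to1$. Fix such a $\xi$. Since $E$ is continuous, it is bounded. Below, $C$ depends only on $\alpha$.

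Let $n\geq2$, $r=1-1/n$ and $D(s)=(1-r)|F'(re^{is}\xi)|$. By \eqref{def_cesaro}, the $n$-th Taylor coefficient of
\[H(z)=\frac{F(\xi z)-F(r\xi)}{(1-z)^{1+\alpha}}\]
is $A_n^\alpha\big(S_n^\alpha F(\xi)-F(r\xi)\big)$. Cauchy's formula for $H'$ on the circle $|z|=r$ gives
\[|S_n^\alpha F(\xi)-F(r\xi)|\leq\frac{C}{n^{1+\alpha}}\int_{-\pi}^\pi|H'(re^{is})|\,ds.\]
For $|s|\leq\pi$, the quantity $|1-re^{is}|$ is comparable to $n^{-1}+|s|$. Hence
\[|H'(re^{is})|\leq\frac{CnD(s)}{(n^{-1}+|s|)^{1+\alpha}}+\frac{Cn}{(n^{-1}+|s|)^{2+\alpha}}\left|\int_0^sD(s')\,ds'\right|.\]
By Fubini's theorem, the integral of the second term is at most a constant times that of the first. We conclude that
\begin{equation}\label{cesaro1}
|S_n^\alpha F(\xi)-F(r\xi)|\leq C\int_{-\pi}^\pi\frac{n\,D(s)}{(1+n|s|)^{1+\alpha}}\,ds.
\end{equation}

For $j\geq0$ with $2^j\leq n$ put $\kappa_j=1-2^j/n$. Given $|s|\leq\pi$, let $j\geq0$ be the least integer with $|s|\leq2\pi2^j/n$. Then $2^j\leq n$, $2^j\leq C(1+n|s|)$ and $n2^{-j}\leq CP_{\kappa_j}(e^{is})$. Therefore
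\begin{equation}\label{cesaro2}
\frac n{(1+n|s|)^{1+\alpha}}\leq C\sum_{1\leq2^j\leq n}2^{-j\alpha}P_{\kappa_j}(e^{is}).
\end{equation}
The functions $U$ and $\re(1/G)$ are harmonic, and $\re(1/G)\leq1/\re G$. So \eqref{derivada}, the Cauchy--Schwarz inequality and Poisson's formula give
\[\frac1{2\pi}\int_{-\pi}^\pi D(s)P_{\kappa_j}(e^{is})\,ds\leq2\left(U(\kappa_jr\xi)\re\frac1{G(\kappa_jr\xi)}\right)^{1/2}\leq2E(\kappa_jr).\]
Combining this with \eqref{cesaro1} and \eqref{cesaro2},
\[|S_n^\alpha F(\xi)-F(r\xi)|\leq C\sum_{1\leq2^j\leq n}2^{-j\alpha}E(\kappa_jr).\]
For each fixed $j$ we have $\kappa_jr\to1$ as $n\to\infty$. The right side thus tends to zero by dominated convergence, and $S_n^\alpha F(\xi)\to f(\xi)$.
\end{proof}

\end{document}
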